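\documentclass[envcountsect,envcountsame]{llncs}
\usepackage{amsmath,amssymb,enumerate,xspace}
\spnewtheorem{algorithm}[theorem]{Algorithm}{\bf}{\rm}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\co}[1]{\overline{#1}}
\newcommand{\GF}{\mathrm{GF}(2)}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\Sm}{\mbox{\sl Small}}
\newcommand{\Tab}{\mbox{\sl Table}}
\newcommand{\maxsat}{\textsc{Max-SAT}\xspace}
\newcommand{\numsat}{\textsc{\#SAT}\xspace}
\newcommand{\sat}{\textsc{SAT}\xspace}

\begin{document}

\title{Faster satisfiability algorithms for bounded rank-width,
with no decomposition given}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We solve \numsat and \maxsat in time $2^{2t^2/7+O(t)}|\phi|^{O(1)}$ on CNF
formulas $\phi$ of signed rank-width~$t$. The coefficient of $t^2$ is $3/2$ in
the algorithm of Ganian, Hlin\v{e}n\'y and Obdr\v{z}\'alek, and later work
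gives $3/4$. Both bounds need a decomposition to be supplied, and ours does
not. To achieve this we compute an optimal branch-decomposition of any
connectivity function of branch-width $k$ in time $2^{O(k)}n^{O(1)}$, improving
the dependence $2^{O(k^2)}$ of Korhonen and Oum. On a given linear ordering our
coefficient drops to $1/4$, which is optimal unless satisfiability of general
CNF formulas can be decided exponentially faster than by exhaustive search.

\medskip\keywordname\
model counting; satisfiability; rank-width; branch-width; tangles;
parameterized complexity.
\end{abstract}

\section{Introduction}

Given a formula $\phi$ in conjunctive normal form, \numsat asks how many
assignments satisfy $\phi$, and \maxsat asks how many clauses a single
assignment can satisfy. These hard problems become fixed-parameter tractable
when the signed graph recording the occurrences of variables in clauses has
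small width. Fischer, Makowsky and Ravve \cite{FMR} proved this for \numsat and
clique-width. Ganian, Hlin\v{e}n\'y and Obdr\v{z}\'alek \cite{GHO} passed to
the \emph{signed rank-width} $t$, which can be exponentially smaller. They
solved both problems in time $O(t^3\,2^{3t(t+1)/2}|\phi|)$ on a given
decomposition.

Two costs determine the dependence on $t$. The first is that of dynamic
programming. The best bound we know of follows from S{\ae}ther, Telle and
Vatshelle \cite{STV}, whose algorithms are cubic in the ps-width of a given
decomposition. This width is at most the number of subspaces of $\GF^t$, which
leads to time $2^{3t^2/4}|\phi|^{O(1)}$.

The second cost is that of finding the decomposition. An approximation ratio
gets squared in the exponent, so the ratio $3$ of Oum and Seymour \cite{OS06}
yields only $2^{27t^2/4+O(t)}$. The exact algorithm \cite{HO} used in
\cite{GHO} is at least doubly exponential in $t$. Korhonen and Oum \cite{KO}
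recently achieved $2^{O(t^2)}$, but with a constant so large that this step
still dominates the computation. We reduce both costs.

\begin{theorem}\label{thm:main}
Given only a CNF formula $\phi$, one can solve \numsat and \maxsat
deterministically in time
$$2^{\frac27t^2+O(t)}\cdot|\phi|^{O(1)},$$
where $t$ is the signed rank-width of $\phi$.
\end{theorem}

The decomposition comes from a general result. It also gives
single-exponential exact algorithms for the rank-width, branch-width and
carving-width of graphs, and for the branch-width of matroids.

\begin{theorem}\label{thm:bw}
Given $k$ and an oracle for a connectivity function $f$ on $n$ elements, one
can find a branch-decomposition of $f$ of width at most $k$, or conclude that
there is none, deterministically with $2^{O(k)}n^{O(1)}$ steps and oracle
calls.
\end{theorem}

How small can the coefficient of $t^2$ be? Bergougnoux, Korhonen and Nederlof
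\cite{BKN} showed that a quadratic exponent is necessary for independent set
under the exponential time hypothesis. That hypothesis has since been reported
false (see \cite{MIT}). We therefore use the following one, which concerns
clauses of unrestricted length and remains open \cite{CDL,MIT}.
\emph{CNF-SETH} states that for no $\varepsilon>0$ can \sat with $n$ variables
and $m$ clauses be decided in time $2^{(1-\varepsilon)n}m^{O(1)}$.

\begin{theorem}\label{thm:linear}
Let $\phi$ be given with a linear ordering of width $t$.
\begin{enumerate}[a)]
\item \numsat and \maxsat can be solved in time $2^{t^2/4+O(t)}|\phi|^{O(1)}$.
\item Under CNF-SETH, for no $\varepsilon>0$ can \sat be decided in time
$2^{(1/4-\varepsilon)t^2}|\phi|^{O(1)}$.
\end{enumerate}
\end{theorem}

Thus, under CNF-SETH, the optimal coefficient is $1/4$ for linear orderings
and lies between $1/4$ and $2/7$ in Theorem~\ref{thm:main}. We have not been
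able to close the latter gap.

Section~\ref{sec:width} introduces the width measures, and
Section~\ref{sec:bw} proves Theorem~\ref{thm:bw}. Sections~\ref{sec:count}
and~\ref{sec:max} give the algorithms for \numsat and \maxsat, and can be read
without Section~\ref{sec:bw}. The lower bound is in Section~\ref{sec:lower}.

\section{Overview of the width measures}\label{sec:width}

\subsection{Branch-width and tangles}

Let $V$ be a finite set with $|V|\ge2$. We write $\co X=V\setminus X$ and
$X+v=X\cup\{v\}$. A \emph{connectivity function} is a map $f:2^V\to\mathbb Z$
with $f(\emptyset)=0$, $f(X)=f(\co X)$ and
$f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$. Such a map is nonnegative. We call $f(X)$
the \emph{order} of $X$.

For disjoint $P$ and $Q$, the sets of minimum order among those with
$P\subseteq X\subseteq\co Q$ are closed under union and intersection. The least
and the greatest of them can be found in polynomial time by submodular
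minimization \cite{Sch}.

A \emph{branch-decomposition} of $f$ is a tree with degrees $1$ and $3$ whose
leaves are the elements of $V$. Each edge separates a set of leaves from its
complement, and the \emph{width} of the tree is the largest order of such a
set. The \emph{branch-width} $\bw(f)$ is the least possible width. The width of
a \emph{linear ordering} of $V$ is that of the corresponding caterpillar, that
is, the largest order of a prefix or a singleton.

\begin{definition}\rm
A \emph{tangle of order $k+1$} is a family $\tau$ of sets of order at most $k$
such that
\begin{enumerate}[(T1)]
\item if $f(X)\le k$, then $X\in\tau$ or $\co X\in\tau$;
\item no three members of $\tau$, distinct or not, cover $V$;
\item $V\setminus\{v\}\notin\tau$ for all $v\in V$.
\end{enumerate}
\end{definition}
By (T1) and (T2), a tangle also satisfies
\begin{enumerate}
\item[(T4)] a set of order at most $k$ that lies in the union of two members is
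a member.
\end{enumerate}

\begin{theorem}[\cite{RS}; see also \cite{OS07}]\label{thm:dual}
A connectivity function $f$ has a tangle of order $k+1$ if and only if
$\bw(f)>k$.
\end{theorem}

\subsection{Rank-width of CNF formulas}

Let $\phi$ have variable set $W$ and clause set $C$, and put $V=W\cup C$. The
graphs $F^+$ and $F^-$ on $V$ join each variable to the clauses in which it
occurs positively and negatively, respectively. For a graph $G$, let
$\rho_G(U)$ be the $\GF$-rank of the adjacency matrix between $U$ and $\co U$.
This is a connectivity function \cite{OS06}, and hence so is
$\rho^\pm=\rho_{F^+}+\rho_{F^-}$.

\begin{definition}[\cite{GHO}]\rm
The \emph{signed rank-width} of $\phi$ is $\bw(\rho^\pm)$. Decompositions and
linear orderings of $\phi$ are those of $\rho^\pm$.
\end{definition}

Let $M$ be the literal--clause incidence matrix over $\GF$. For $U\subseteq V$,
let $M_U$ be the submatrix with rows the literals of the variables in $U$ and
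columns $C\setminus U$. Let $\ca L_U$ be the row space of $M_U$, and $\ca C_U$
the column space of $M_{\co U}$. The \emph{$U$-label} of a literal from $U$ is
its row in $\ca L_U$. The $U$-label of a clause in $U$ is its column in
$\ca C_U$.

\begin{proposition}\label{pro:labels}
We have $\dim\ca L_U+\dim\ca C_U\le\rho^\pm(U)$. For disjoint $X,Y\subseteq V$
there is a unique bilinear form on $\ca L_X\times\ca C_Y$ taking the labels of
a literal $\ell$ and a clause $c$ to $M[\ell,c]$. It is nondegenerate if
$Y=\co X$.
\end{proposition}

\begin{proof}
Split the rows of $M_U$ and of $M_{\co U}$ by sign. As $F^+$ and $F^-$ are
bipartite, the ranks of the four resulting blocks add up to $\rho^\pm(U)$. This
gives the inequality.

Let $M'$ be the submatrix of $M$ given by the literals from $X$ and the clauses
in $Y$. The value $u^TM'v$ vanishes if $u$ is a dependency among the rows of
$M_X$, or if $v$ is a dependency among the columns of $M_{\co Y}$. So it
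depends only on the corresponding combinations of labels. For $Y=\co X$ all
three matrices coincide, and the form is nondegenerate.
\qed\end{proof}

\section{Algorithm for optimal branch-decompositions}\label{sec:bw}

This section proves Theorem~\ref{thm:bw}. We assume that every singleton has
order at most $k$, since otherwise $\bw(f)>k$. Throughout, \emph{tangle} means
a tangle of order $k+1$, and \emph{quickly} means with $2^{O(k)}n^{O(1)}$ steps
and oracle calls.

\subsection{Informal notes}

We search for a tangle. The search has two ingredients.
\begin{itemize}
\item A recursive procedure determines which side of a given cut must belong to
the tangle. If it gets stuck, it has found a cut at which the search can be
divided into two smaller ones.
\item A tangle is represented by only $2^{O(k)}+n$ sets, which we call a
skeleton. We build skeletons of increasing order, each from the previous one.
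\end{itemize}

Dividing along well-connected cuts and branching on an uncovered element are
both taken from Korhonen and Oum \cite{KO}. They use these ideas to reach
$n\le2^{O(k)}$, and then run the $n^{O(k)}$ algorithm of \cite{OS07}. Skeletons
let us avoid that last step. Computing tangles by increasing order, in time
$n^{O(k)}$, is due to Grohe and Schweitzer \cite{GS}.

\subsection{Guards, chains and skeletons}

A \emph{split} of a set $A$ consists of two sets of order less than $f(A)$
whose union is $A$. A \emph{guard} of $A$ is a family $\ca R$ of at most $4^k$
subsets of $A$ such that, for every $X\subseteq V$,
\begin{enumerate}[(G1)]
\item $X$ or $\co X$ includes a member of $\ca R$;
\item if $X$ includes a member of $\ca R$, then $f(X\cup A)\le f(X)$.
\end{enumerate}

\begin{lemma}\label{lem:guard}
If $f(A)\le k$, then a split or a guard of $A$ can be found quickly.
\end{lemma}

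\begin{proof}
For $P\subseteq A$, let $Z(P)$ be the greatest set of minimum order between $P$
and $A$. Put $g(P)=f(Z(P))\le f(A)$. Grow a binary tree of pairs $(P_1,P_2)$
from the root $(\emptyset,\emptyset)$. If $g(P_j)=f(A)$ for some $j$, the node
is a leaf and we put one such $P_j$ into $\ca R$. Otherwise, if
$Z(P_1)\cup Z(P_2)=A$, we have found a split. In the remaining case choose
$v\in A$ outside this union, and create the children $(P_1+v,P_2)$ and
$(P_1,P_2+v)$. Since $g(P_j+v)>g(P_j)$, the depth is at most $2k$.

Suppose no split is found. Given $X$, we can descend to a leaf while keeping
$P_1\subseteq X$ and $P_2\subseteq\co X$, which proves (G1). If $X$ includes a
member of $\ca R$, then $f(X\cap A)\ge f(A)$, and submodularity gives (G2).
\qed\end{proof}

Let $f/A$ be the connectivity function obtained by merging the nonempty set $A$
into one element. We identify the subsets of its ground set with the subsets of
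$V$ that include $A$ or avoid it. Their order is unchanged, and we keep writing
$f(X)$ for it.

\begin{definition}\rm
A \emph{chain} is a sequence $f_0=f,f_1,\dots,f_s$ with ground sets $V_i$,
where $f_i=f_{i-1}/A_i$ and each $A_i\subseteq V_{i-1}$ has order at most $k$
and comes with a guard for $f_{i-1}$. A tangle of $f$ \emph{follows} the chain
if it contains $A_1,\dots,A_s$. A \emph{fork} is a set $Y\subseteq V_s$ of
order at most $k$ with $|Y|,|\co Y|\ge2$, together with guards of both $Y$ and
$\co Y$ for $f_s$.
\end{definition}

Every single element of $V_i$ has order at most $k$ and belongs to every tangle
that follows the chain. Such a tangle thus restricts to a tangle of $f_i$.

Fix a chain. For $X\subseteq V_i$ of order at most $k$, the procedure
$\Sm_i(X)$ either returns one of $X,\co X$, or interrupts the whole computation
with a fork. For $i=s$ it works as follows.
\begin{enumerate}[1.]
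\item If $X$ or $\co X$ has at most one element, return that set.
\item Apply Lemma~\ref{lem:guard} to $X$ and $\co X$. If both get a guard,
report this fork.
\item Otherwise we have a split $Y=Y_1\cup Y_2$ with $Y\in\{X,\co X\}$. Call
$\Sm_s(Y_1)$ and $\Sm_s(Y_2)$. Return $Y$ if these calls return $Y_1$ and
$Y_2$, and return $\co Y$ if not.
\end{enumerate}
For $1\le i\le s$, the call $\Sm_{i-1}(X)$ chooses $Y\in\{X,\co X\}$ including
a member of the guard of $A_i$. By (G2) it may call $\Sm_i(Y\cup A_i)$. It
returns $Y$ if that call returns $Y\cup A_i$, and $\co Y$ if not.

The recursion in step 3 has depth at most $k$, so every call runs quickly.

\begin{lemma}\label{lem:small}
Every set returned by $\Sm_i$ belongs to every tangle that follows the chain.
\end{lemma}

\begin{proof}
This is clear in step 1. The other cases follow by induction from (T4). In step
3 use $Y=Y_1\cup Y_2$ or $\co Y\subseteq\co{Y_j}$. For $\Sm_{i-1}$ use
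$Y\subseteq Y\cup A_i$ or $\co Y\subseteq\co{Y\cup A_i}\cup A_i$.
\qed\end{proof}

\begin{definition}\rm
Let $\ca Q$ be a family of subsets of $V_i$. A set is \emph{$\ca Q$-heavy} if
it includes a member of $\ca Q$, and \emph{$\ca Q$-light} otherwise. The family
is
\begin{itemize}
\item \emph{$h$-linked} if $f(X)\ge h$ whenever $X\subseteq V_i$ and $\co X$
are both heavy;
\item a \emph{skeleton of order $h$} if it is $h$-linked, all sets
$V_i\setminus\{v\}$ are heavy, and no three light sets cover $V_i$;
\item \emph{$h$-complete} if, on every input of order at most $h$ on which
$\Sm_i$ returns a set, the complement of that set is heavy.
\end{itemize}
\end{definition}

The family $\{\emptyset\}$ is a skeleton of order $0$. For a skeleton of order
$k+1$, the light sets of order at most $k$ satisfy (T1)--(T3). So a skeleton of
order $k+1$ on $V_0$ certifies $\bw(f)>k$.

\begin{lemma}\label{lem:complete}
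For $h\le k$, every skeleton of order $h$ on $V_s$ is $h$-complete.
\end{lemma}

\begin{proof}
We use induction on the order of the input. Step 1 is clear. Suppose step 3
returns $Y$. Then $\co{Y_1}$ and $\co{Y_2}$ are heavy. Their order is less than
$h$, so $Y_1$ and $Y_2$ are light. As $Y_1,Y_2,\co Y$ cover $V_s$, the set
$\co Y$ is heavy. If step 3 returns $\co Y$, then some $\co{Y_j}$ was returned.
Hence $Y_j$ is heavy, and so is $Y$.
\qed\end{proof}

The next lemma is the central step.

\begin{lemma}[Upgrading]\label{lem:up}
Let $h\le k$ and let $\ca Q$ be a family of $2^{O(k)}n$ subsets of $V_i$. There
is a quick procedure that finds a fork, or fails, or outputs a skeleton
$\ca Q'$ of order $h+1$ on $V_i$ with at most $3^{3h+1}+n$ members.

If $\ca Q$ is $h$-linked and $h$-complete, and some tangle follows the chain,
then the procedure does not fail, and any output $\ca Q'$ is $h$-complete.
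\end{lemma}

\begin{proof}
For $P\subseteq V_i$ we compute a number $r(P)$ as follows. For each
$Q\in\ca Q$ disjoint from $P$, find the least set $X$ of minimum order with
$P\subseteq X\subseteq\co Q$. If $f(X)\le h$, call $\Sm_i(X)$. Let $r(P)$ be
the least order of such an $X$ for which the call returns $X$, and let
$r(P)=h+1$ if there is none.

Grow a ternary tree of triples $(P_1,P_2,P_3)$ from the root
$(\emptyset,\emptyset,\emptyset)$. If $r(P_j)=h+1$ for some $j$, the node is a
leaf and we put one such $P_j$ into $\ca Q'$. Otherwise look for $v\in V_i$
with
\begin{equation}\label{eq:v}
r(P_j+v)>r(P_j)\qquad\mbox{for } j=1,2,3,
\end{equation}
and fail if there is none. The three children arise by adding $v$ to one of the
three sets. The depth is at most $3h+1$. If $X_1,X_2,X_3$ cover $V_i$, we can
descend to a leaf while keeping $P_j\subseteq X_j$. So one of the three sets is
$\ca Q'$-heavy.

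Add all sets $V_i\setminus\{v\}$ to $\ca Q'$. Test whether $\ca Q'$ is
$(h+1)$-linked, by one minimization for each pair of members. If it is, output
it. If not, we have a set $X$ of order at most $h$ with both sides
$\ca Q'$-heavy. Call $\Sm_i(X)$, and fail if this call returns a set. This
proves the first assertion.

Now assume the hypotheses of the second assertion. Let $\tau$ be the
restriction to $V_i$ of a tangle following the chain, and suppose no fork is
found. Call $X$ \emph{visible} if $X\in\tau$, $f(X)\le h$, and $\co X$ is
$\ca Q$-heavy. Let $r^*(P)$ be the least order of a visible superset of $P$, or
$h+1$ if there is none.

\smallskip\noindent
\emph{Every computed value $r(P)$ equals $r^*(P)$.}
Lemma~\ref{lem:small} gives $r(P)\ge r^*(P)$. Conversely, let $X^*\supseteq P$
be visible of order $r^*(P)$, and let $Q\in\ca Q$ avoid $X^*$. The set $X$
computed for $P$ and $Q$ has $f(X)\le f(X^*)$, so it suffices to show that
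$\Sm_i(X)$ returns $X$. Suppose it returns $\co X$. Then $X$ is $\ca Q$-heavy
by completeness, and $\co X\supseteq Q$ is heavy too. Hence $f(X)=h=f(X^*)$. So
$X^*$ also has minimum order between $P$ and $\co Q$, and $X\subseteq X^*$.
This gives $X\in\tau$, contradicting $\co X\in\tau$.

\smallskip\noindent
\emph{An element satisfying \eqref{eq:v} exists.}
Let $r^*(P)=p\le h$, and consider the visible supersets of $P$ of order $p$. We
claim that their union is in $\tau$. Let $Y$ be a union of one or more of them,
with $f(Y)\le p$ and $Y\in\tau$, and let $X$ be another one. The set $X\cap Y$
includes $P$ and has a heavy complement. If its order were less than $p$, it
would be visible by (T4), contrary to the definition of $p$. So submodularity
gives $f(X\cup Y)\le p$, and $X\cup Y\in\tau$ by (T4). The claim follows by
induction. The union contains every $v$ with $r^*(P+v)\le p$. By (T2), some $v$
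lies outside the three unions obtained for $P_1,P_2,P_3$.

\smallskip
Finally, let $X$ be any set of order at most $h$ that $\Sm_i$ can return. It is
visible, by Lemma~\ref{lem:small} and completeness. So it includes no set of
$r^*$-value $h+1$. By (T2) and (T3) it includes no set $V_i\setminus\{v\}$.
Thus $X$ is $\ca Q'$-light, and therefore $\co X$ is $\ca Q'$-heavy. This shows
that the final test cannot lead to failure, and that $\ca Q'$ is $h$-complete.
\qed\end{proof}

A skeleton of $f_s$ need not certify anything about $f$, so we undo the mergers
one at a time. Let $A=A_i$ have guard $\ca R$. For a family $\ca Q$ on $V_i$,
define the following family on $V_{i-1}$:
$$
\ca Q^+=\{Q\in\ca Q: Q\cap A=\emptyset\}\cup
\{(Q\setminus A)\cup R: Q\in\ca Q,\ Q\supseteq A,\ R\in\ca R\}.
$$

\begin{lemma}[Lifting]\label{lem:lift}
If $\ca Q$ is a $k$-complete skeleton of order $k+1$ on $V_i$, then $\ca Q^+$
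is $k$-complete and $(k+1)$-linked on $V_{i-1}$.
\end{lemma}

\begin{proof}
Let a call of $\Sm_{i-1}$ choose $Y\supseteq R\in\ca R$. If it returns $Y$,
then $\co Y\setminus A$ is $\ca Q$-heavy, so $\co Y$ is $\ca Q^+$-heavy. If it
returns $\co Y$, then $Y\cup A$ includes some $Q\in\ca Q$. So $Y$ includes the
member $Q$ or the member $(Q\setminus A)\cup R$ of $\ca Q^+$. This proves
completeness.

Next let $X$ be $\ca Q^+$-heavy of order at most $k$. We claim that
$\co X\setminus A$ is $\ca Q$-light. If $X$ includes a member
$(Q\setminus A)\cup R$, then $X\cup A$ is $\ca Q$-heavy and has order at most
$k$ by (G2). Otherwise both $X\cup A$ and $X\setminus A$ are $\ca Q$-heavy, and
one of them has order at most $k$ by (G1) and (G2). In either case we get a
heavy set of order at most $k$ whose complement includes $\co X\setminus A$.
That complement is light, which proves the claim.

The set $A$ is $\ca Q$-light as well, since $f(A)\le k$ and $\co A$ is heavy.
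So if $X$ and $\co X$ were both $\ca Q^+$-heavy, the three $\ca Q$-light sets
$X\setminus A$, $\co X\setminus A$ and $A$ would cover $V_i$.
\qed\end{proof}

\subsection{The search algorithm}

\begin{algorithm}[deciding whether $\bw(f)\le k$]\label{alg:bw}
Keep a list of chains, initially containing only the chain with $s=0$. While
the list is nonempty, remove a chain and process it as follows.
\begin{enumerate}[1.]
\item Start with $\ca Q=\{\emptyset\}$ on $V_s$. For $h=0,\dots,k$, replace
$\ca Q$ by its upgrade (Lemma~\ref{lem:up}).
\item For $i=s,\dots,1$, replace $\ca Q$ by the upgrade of $\ca Q^+$ on
$V_{i-1}$, with $h=k$.
\item Stop and answer ``$\bw(f)>k$''.
\end{enumerate}
If an upgrade fails, discard the chain. If it finds a fork $Y$, discard the
chain and add to the list its two extensions by $A_{s+1}=Y$ and
$A_{s+1}=\co Y$. When the list is empty, answer ``$\bw(f)\le k$''.
\end{algorithm}

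\begin{proof}[Algorithm~\ref{alg:bw}\,/\,Theorem~\ref{thm:bw}]
A fork replaces a ground set of size $n'$ by two ground sets of sizes
$n_1,n_2\ge3$ with $(n_1-2)+(n_2-2)=n'-2$. So fewer than $2n$ chains are
processed. Each has length at most $n$ and is processed quickly.

If step 3 is reached, we hold a skeleton of order $k+1$ on $V_0$, and the
answer is correct. Conversely, suppose $\bw(f)>k$, and let $\tau$ be a tangle
given by Theorem~\ref{thm:dual}. It follows the initial chain. On a chain
followed by $\tau$, Lemmas~\ref{lem:complete}, \ref{lem:up} and~\ref{lem:lift}
show inductively that each upgrade receives an $h$-linked and $h$-complete
family. Hence no upgrade fails. If a fork is found, then $\tau$ follows one of
the two extensions by (T1). So step 3 is eventually reached.

To construct a decomposition we use the usual self-reduction
(cf.~\cite{OS07}). Suppose $\bw(f)\le k$ and $n\ge3$. Some two leaves $u,v$ of
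an optimal decomposition share a neighbour, and then $\bw(f/\{u,v\})\le k$.
Conversely, for any pair $u,v$, a decomposition of $f/\{u,v\}$ of width at most
$k$ extends to one of $f$. We find a suitable pair by trying all of them, and
repeat. This takes $O(n^3)$ runs of the decision algorithm.
\qed\end{proof}

\section{Algorithm for model counting}\label{sec:count}

Let $u(\nu)$ be the number of clauses of $\phi$ falsified by an assignment
$\nu$, and put $p_\phi(z)=\sum_\nu z^{u(\nu)}$. Then $p_\phi(0)$ is the number
of models. We compute in the ring $\mathbb Z_{2^N}$ of integers modulo $2^N$,
in which all odd numbers are invertible.

\begin{theorem}\label{thm:count}
Given $\phi$, a decomposition of width $t$, and $z\in\mathbb Z_{2^N}$, one can
compute $p_\phi(z)\in\mathbb Z_{2^N}$ with
$$2^{\frac27t^2+O(t)}\cdot|\phi|$$
ring operations and elementary steps, after preprocessing in time
$(|\phi|+N)^{O(1)}$. For a linear ordering, $\frac27$ can be replaced by
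$\frac14$.
\end{theorem}

\subsection{Informal notes}

As in \cite{BTV,GHO}, a partial solution is described by spans of labels. The
tables of \cite{GHO} also record what the rest of the formula is expected to
supply, and combining them takes time cubic in the number of possible spans. We
make two changes.
\begin{itemize}
\item We apply inclusion--exclusion to the clauses, an idea going back to Iwama
\cite{Iwa}. Literals and clauses then play the same role.
\item The work at a node becomes a sum over six subspaces arranged in a
hexagon. We evaluate it with zeta transforms, choosing the order of summation
according to the dimensions.
\end{itemize}
Fast transforms on the subspace lattice are known \cite{BHK,PW}, and they give
a fast convolution with respect to span \cite{PW}. Our difficulty is that the
two subspaces being combined must also satisfy orthogonality constraints.

\subsection{Sums over subspaces}

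The space $\GF^d$ has at most $4\cdot2^{j(d-j)}$ subspaces of dimension $j$,
and $O(2^{d^2/4})$ subspaces in all. They can be listed and indexed by their
reduced echelon forms with overhead $d^{O(1)}$. The \emph{zeta transform} of a
table $a$ indexed by subspaces is $\hat a[K]=\sum_{L\le K}a[L]$. We include a
short proof of the known bound that we need.

\begin{lemma}[cf.~\cite{BHK,PW}]\label{lem:zeta}
The zeta transform on $\GF^d$ and its inverse have linear circuits over
$\mathbb Z_{2^N}$ of size $2^{d^2/4+O(d)}$, constructible within the same
bound.
\end{lemma}

\begin{proof}
Let $a_j[K]$ be the sum of $a[L]$ over the $j$-dimensional $L\le K$. If
$\dim K=j$, this is $a[K]$. If $\dim K=j+r$ with $r>0$, then
$(2^r-1)\,a_j[K]=\sum_Ha_j[H]$, where $H$ ranges over the fewer than $2^d$
hyperplanes of $K$. So all $a_j[K]$ can be computed by increasing dimension,
and $\hat a[K]=\sum_ja_j[K]$. For the inverse, apply the same computation to
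$\hat a$. Then sum with the M\"obius coefficients $(-1)^r2^{r(r-1)/2}$, where
$r=\dim K-j$.
\qed\end{proof}

A \emph{hexagon of width $t$} consists of binary vector spaces $E_1,\dots,E_6$
with $\dim E_i+\dim E_{i+3}\le t$, and a bilinear form on each
$E_i\times E_{i+1}$. Indices are taken modulo $6$, and the forms may be
degenerate. For tables $a,b,c$ of indeterminates, define
$$
\Phi=\sum a[K_1,K_4]\;b[K_2,K_5]\;c[K_3,K_6].
$$
The sum is over all subspaces $K_i\le E_i$ with $K_i\perp K_{i+1}$ for all $i$.
Each table has $O(2^{t^2/4})$ entries.

\begin{lemma}\label{lem:hex}
The form $\Phi$ has an arithmetic circuit over $\mathbb Z_{2^N}$ of size
$2^{2t^2/7+O(t)}$, constructible within the same bound. If
$\dim E_i+\dim E_{i+3}\le2$ for some $i$, then $2/7$ can be replaced by $1/4$.
\end{lemma}

\begin{proof}
We say that a computation has \emph{cost} $e$ if its size is $2^{et^2+O(t)}$.
By Lemma~\ref{lem:zeta}, the zeta transforms of $a,b,c$ in either or both
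arguments have cost $1/4$. We compute all of them. Let $K_j^*$ denote the space
of vectors in $E_j$ orthogonal to both $K_{j-1}$ and $K_{j+1}$. Rotations and
reflections of the hexagon only rename the tables and their arguments.

For the second assertion we may take $i=3$. Loop over the $O(1)$ pairs
$K_3,K_6$ and over all $K_1\perp K_6$ and $K_4\perp K_3$. The remaining sum of
$b[K_2,K_5]$ over $K_2\le K_2^*$ and $K_5\le K_5^*$ is one entry of a
transformed table. So the cost is $1/4$.

For the first assertion let $t\ge1$. Enlarge the spaces, extending the forms
and tables by zero, so that $d_i=\dim E_i/t$ satisfies $d_i+d_{i+3}=1$. By
symmetry we may assume
$$d_1+d_3+d_5\le\tfrac32,\qquad d_1\ge d_3\ge d_5.$$

\smallskip\noindent
\emph{Case 1: $d_1^2+d_3^2+d_5^2\le8/7$.}
Loop over $K_1,K_3,K_5$. The remaining sums over $K_j\le K_j^*$ for $j=2,4,6$
are independent, and each is one entry of a transformed table. The cost of the
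loop is $(d_1^2+d_3^2+d_5^2)/4\le2/7$.

\smallskip\noindent
\emph{Case 2: $d_1^2+d_3^2+d_5^2>8/7$.}
If $d_1\le\frac56$, then $(d_1,d_3,d_5)$ is weakly majorized by
$(\frac56,\frac23,0)$. If $d_1+d_3\le\frac43$, it is weakly majorized by
$(1,\frac13,\frac16)$. Either way the sum of squares would be at most
$\frac{41}{36}<\frac87$. Hence $d_1>\frac56$ and $d_1+d_3>\frac43$, which gives
\begin{equation}\label{eq:range}
d_4,d_5<\tfrac16,\qquad \tfrac13<d_3,d_6<\tfrac23.
\end{equation}

Loop over all pairs $K_4\perp K_5$. The forms define linear maps from $E_3$ to
the dual of $E_2$, and from $E_6$ to the dual of $E_1$. Let $P$ and $Q$ range
over the subspaces of the respective images. Let $c'[P,Q]$ be the sum of
$c[K_3,K_6]$ over all $K_3\perp K_4$ and $K_6\perp K_5$ that are mapped onto
$P$ and $Q$. Computing $c'$ by a scan of $c$ for each pair $K_4,K_5$ has total
cost $(d_3^2+d_4^2+d_5^2+d_6^2)/4<1/4$, by \eqref{eq:range}.

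The pair $K_4,K_5$ contributes $\sum_{P,Q}c'[P,Q]\,H[P,Q]$ to $\Phi$, where
$$
H[P,Q]=\sum_{K_1\le Q^\perp,\ K_2\le P^\perp,\ K_1\perp K_2}
a[K_1,K_4]\;b[K_2,K_5].
$$
Let $\dim P=pt$ and $\dim Q=qt$. We can compute $H[P,Q]$ by looping over
$K_1\le Q^\perp$ and looking up the sum over $K_2$ in a transform of $b$. This
has cost $(d_1-q)^2/4$. Symmetrically, we can loop over $K_2\le P^\perp$ at
cost $(d_2-p)^2/4$. We take the cheaper option. There are at most $(t+1)^2$
choices of $(p,q)$, so it remains to prove that
$$
e=\frac{d_4^2+d_5^2}4+p(d_3-p)+q(d_6-q)
+\frac{\min\{(d_1-q)^2,(d_2-p)^2\}}4\ \le\ \frac27 .
$$

Put $\theta=(7d_6-2)/3$ and $\theta'=(7d_3-2)/3$. Then $\theta+\theta'=1$, and
both exceed $1/9$ by \eqref{eq:range}. Bound the minimum by the average with
weights $\theta$ and $\theta'$. Since $d_1=1-d_4$ and $d_2=1-d_5$, we obtain
$e\le\psi(\theta,d_4,q)+\psi(\theta',d_5,p)$, where
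$$
\psi(\theta,\delta,q)=\frac{\delta^2}4+q\Big(\frac{3\theta+2}7-q\Big)
+\frac\theta4(1-\delta-q)^2 .
$$
Substituting $q=\frac17+x$ and maximizing over $x$ gives
\begin{align*}
\psi(\theta,\delta,q)
&=\frac{12\theta+1}{49}-\frac{3\theta}7\delta+\frac{\delta^2}4
 +\frac\theta4(\delta+x)^2-x^2\\
&\le\frac{12\theta+1}{49}
 +\delta\left[\delta\Big(\frac14+\frac\theta{4-\theta}\Big)
 -\frac{3\theta}7\right].
\end{align*}
The square bracket is negative for $0\le\delta\le\frac16$ and
$\frac19\le\theta\le1$. Indeed, it is increasing in $\delta$ and convex in
$\theta$. At $\delta=\frac16$ its values at the two ends are
$\frac{13}{280}-\frac1{21}<0$ and $\frac7{72}-\frac37<0$. Therefore
$e\le\big(12(\theta+\theta')+2\big)/49=2/7$.
\qed\end{proof}

\subsection{The dynamic programming algorithm}

A \emph{free pair} on $U\subseteq V$ consists of an assignment $\nu$ to
$W\cap U$ and a set $D\subseteq C\cap U$ such that no true literal of $\nu$
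occurs in a clause of $D$. Its \emph{weight} is $(z-1)^{|D|}$. Its \emph{shape}
is $(\Sigma,\Gamma)$, where $\Sigma\le\ca L_U$ is spanned by the $U$-labels of
the true literals and $\Gamma\le\ca C_U$ by the $U$-labels of $D$. Let
$\Tab_U[\Sigma,\Gamma]$ be the total weight of the free pairs on $U$ with this
shape.

We use the theorem of Baur and Strassen \cite{BS} in its division-free form.
From an arithmetic circuit of size $s$ for a polynomial, one can construct in
linear time a circuit of size $O(s)$ for all its first partial derivatives.

\begin{algorithm}[Theorem~\ref{thm:count}]\label{alg:count}
Root the decomposition by subdividing an edge, and identify each node with the
set $U$ of leaves below it. Precompute bases of the label spaces and the
matrices of the forms of Proposition~\ref{pro:labels} used below.
\begin{enumerate}[1.]
\item At each leaf, fill in $\Tab_U$ by listing the two free pairs.
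\item Process the other nodes $U$ from the leaves to the root. Let $X,Y$ be the
children of $U$, and let $Z=\co U$.
\begin{enumerate}[a)]
\item Construct the circuit of Lemma~\ref{lem:hex} for the hexagon
$$(E_1,\dots,E_6)=(\ca L_X,\ca C_Y,\ca L_Z,\ca C_X,\ca L_Y,\ca C_Z).$$
\item Evaluate all derivatives $\partial\Phi/\partial c[K_3,K_6]$, with the
entries of $\Tab_X$ in place of $a$ and those of $\Tab_Y$ in place of $b$.
\item Recover $\Tab_U$ by inverse zeta transforms in both arguments from
\begin{equation}\label{eq:join}
\sum_{\Sigma\le K_6^\perp,\ \Gamma\le K_3^\perp}\Tab_U[\Sigma,\Gamma]
=\frac{\partial\Phi}{\partial c[K_3,K_6]} .
\end{equation}
Here $K_6^\perp$ is taken in $\ca L_U$ and $K_3^\perp$ in $\ca C_U$.
\end{enumerate}
\item Output the only entry of $\Tab_V$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Algorithm~\ref{alg:count}\,/\,Theorem~\ref{thm:count}]
The label spaces of $V$ are zero. By the binomial theorem, the only entry of
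$\Tab_V$ is
$\sum_\nu\sum_D(z-1)^{|D|}=\sum_\nu z^{u(\nu)}=p_\phi(z)$,
where $D$ ranges over the sets of clauses falsified by $\nu$.

We verify \eqref{eq:join}. Take a free pair on $X$ of shape $(K_1,K_4)$ and one
on $Y$ of shape $(K_5,K_2)$. By Proposition~\ref{pro:labels}, their union is
free exactly when $K_1\perp K_2$ and $K_4\perp K_5$. Every free pair on $U$
arises once in this way, and weights multiply.

Let $(\Sigma,\Gamma)$ be the shape of the union. The $U$-label of a literal
from $X$ defines the same linear functional on $\ca C_Z$ as its $X$-label,
because the two agree on the labels of clauses. The same holds for $Y$, and
with literals and clauses exchanged. So $\Sigma\perp K_6$ is equivalent to
$K_1\perp K_6$ and $K_5\perp K_6$. Likewise $\Gamma\perp K_3$ is equivalent to
$K_2\perp K_3$ and $K_4\perp K_3$. These are exactly the six conditions in
$\Phi$, which proves \eqref{eq:join}.

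The forms between $U$ and $Z$ are nondegenerate. Hence $(K_6^\perp,K_3^\perp)$
runs through all indices of $\Tab_U$, and step 2c recovers the whole table.

Each hexagon has width $t$ by Proposition~\ref{pro:labels}. By
Lemmas~\ref{lem:zeta} and~\ref{lem:hex} and the Baur--Strassen theorem, each of
the $O(|\phi|)$ nodes takes $2^{2t^2/7+O(t)}$ operations. For a linear
ordering, one of $X,Y,Z$ is always a single vertex, and a single vertex has
order at most $2$. So the second assertion of Lemma~\ref{lem:hex} applies.
\qed\end{proof}

Taking $z=0$ and $N=|W|+1$ solves \numsat. Given a decomposition, the number of
arithmetic operations after preprocessing is linear in $|\phi|$, as in
\cite{GHO}.

\section{Algorithm for \maxsat}\label{sec:max}

One evaluation at a large integer gives more than the optimum.

\begin{theorem}\label{thm:max}
Given $\phi$ and a decomposition of width $t$, one can compute for every $j$
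the number $n_j$ of assignments falsifying exactly $j$ clauses, in total time
$2^{2t^2/7+O(t)}|\phi|^{O(1)}$. For a linear ordering, $2/7$ can be replaced by
$1/4$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:count} with $z=2^{|W|+1}$ and $N=(|W|+1)(|C|+1)$. Each
ring operation takes polynomial time. Since $p_\phi(z)=\sum_{j=0}^{|C|}n_jz^j$
and $0\le n_j<z$, the result is the exact value, and the $n_j$ are its digits
in base~$z$.
\qed\end{proof}

\begin{proof}[Theorems~\ref{thm:main} and \ref{thm:linear}\,a]
The answer to \numsat is $n_0$, and the answer to \maxsat is
$|C|-\min\{j:n_j>0\}$. This proves Theorem~\ref{thm:linear}\,a. For
Theorem~\ref{thm:main}, first apply Theorem~\ref{thm:bw} to $\rho^\pm$ with
$k=0,1,2,\dots$ until it succeeds. This gives a decomposition of width $t$ in
time $2^{O(t)}|\phi|^{O(1)}$.
\qed\end{proof}

\section{A lower bound}\label{sec:lower}

We borrow from \cite{BKN} the device of storing a $k\times k$ binary matrix in
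a cut of rank $2k$, with one chosen vertex per row. Our gadgets read the matrix
column by column, which lets them test clauses of any length.

\begin{theorem}\label{thm:red}
Let $\chi$ be a CNF formula with $n$ variables and $m\ge1$ clauses. In time
$2^{O(\sqrt n)}m^{O(1)}$ one can construct a CNF formula $\phi$ with the same
number of models, together with a linear ordering of $\phi$ of width at most
$2\lceil\sqrt n\,\rceil+6$.
\end{theorem}

\begin{proof}
Let $k=\lceil\sqrt n\,\rceil$. Adding variables fixed by unit clauses, we may
assume that $\chi$ has $k^2$ variables. View an assignment as a matrix
$B\in\GF^{k\times k}$, and list $\GF^k$ as $v^1,\dots,v^{2^k}$.

\emph{Rows.} For each $i\le k$ introduce variables $x_{i,v}$ for $v\in\GF^k$,
and $y_{i,0},\dots,y_{i,2^k}$. Add the unit clauses $\neg y_{i,0}$ and
$y_{i,2^k}$. For each $h=1,\dots,2^k$, add at most eight clauses on three
variables expressing the integer equation $y_{i,h}=y_{i,h-1}+x_{i,v^h}$. These
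clauses hold precisely when exactly one $x_{i,v}$ is true and the $y_{i,h}$ are
the partial sums. We take this $v$ as row $i$ of $B$.

\emph{Clauses.} For $j\le k$ and $a\in\GF^k$, let $D_{j,a}$ be the disjunction
of all $x_{i,v}$ with $v_j\ne a_i$. It is false exactly when column $j$ of $B$
equals $a$. For each clause $c$ of $\chi$, introduce variables
$s_{c,0},\dots,s_{c,k}$ and the unit clauses $\neg s_{c,0}$ and $s_{c,k}$. For
all $j$, $a$ and $\beta\in\{0,1\}$, add the \emph{long clause}
$$D_{j,a}\ \vee\ (s_{c,j-1}\ne\beta)\ \vee\ (s_{c,j}=\beta').$$
Here $\beta'=1$ if $\beta=1$ or if setting column $j$ to $a$ satisfies $c$, and
$\beta'=0$ otherwise. These clauses force $s_{c,j}$ to record whether the first
$j$ columns satisfy $c$. So the models of $\phi$ correspond bijectively to
those of $\chi$.

\emph{Ordering.} List the row gadgets first and then the clause gadgets. Within
a gadget, go through the steps $h$ or $j$ in increasing order. At each step
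list the new variables and then the clauses of that step. Put each unit clause
right after its variable.

Every clause comes after its variables, so an edge leaving a prefix joins a
variable in the prefix to a later clause. The variable $x_{i,v}$ occurs in a
long clause only positively, and the corresponding matrix entry is
$$v_j+a_i=(v,e_i)\cdot(e_j,a)\qquad\mbox{over }\GF,$$
where $e_i,e_j$ are unit vectors. These edges therefore contribute rank at most
$2k$. All other edges leaving the prefix are incident with at most three
variables, and these contribute at most $3$ for each sign. So the width is at
most $2k+6$.
\qed\end{proof}

\begin{proof}[Theorem~\ref{thm:linear}\,b]
We may assume $\varepsilon<1/4$. Combined with Theorem~\ref{thm:red}, the
supposed algorithm would decide $\chi$ in time
$2^{(1-4\varepsilon)n+O(\sqrt n)}m^{O(1)}$, contrary to CNF-SETH.
\qed\end{proof}

\section{Conclusions}

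We have lowered the coefficient of $t^2$ in the exponent for \numsat and
\maxsat to $2/7$, and the bound now includes finding the decomposition. That
step turned out to be the cheaper one, since exact branch-width needs only
single-exponential time for every connectivity function. Its polynomial factor
has high degree, and we make no claim of practical efficiency.

The main open question is whether the coefficient $1/4$ can be reached on all
decompositions. Our analysis of Lemma~\ref{lem:hex} attains $2/7$ at a hexagon
with dimensions $(t,t,t/2,0,0,t/2)$ and $p=q=1/7$, so an improvement needs a
better way to treat this case. We do not claim that $2/7$ is optimal. It would
also be interesting to obtain Theorem~\ref{thm:linear}\,a without being given
the ordering.

\begin{thebibliography}{99}

\bibitem{BS} W.~Baur and V.~Strassen. The complexity of partial derivatives.
\emph{Theoret. Comput. Sci.} 22, 1983.

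\bibitem{BKN} B.~Bergougnoux, T.~Korhonen, and J.~Nederlof. Tight lower bounds
for problems parameterized by rank-width. In \emph{STACS 2023}.
arXiv:2210.02117.

\bibitem{BHK} A.~Bj\"orklund, T.~Husfeldt, P.~Kaski, M.~Koivisto, J.~Nederlof,
and P.~Parviainen. Fast zeta transforms for lattices with few irreducibles.
\emph{ACM Trans. Algorithms} 12, 2016.

\bibitem{BTV} B.-M. Bui-Xuan, J.~A. Telle, and M.~Vatshelle. $H$-join
decomposable graphs and algorithms with runtime single exponential in
rankwidth. \emph{Discrete Appl. Math.} 158, 2010.

\bibitem{CDL} M.~Cygan, H.~Dell, D.~Lokshtanov, D.~Marx, J.~Nederlof,
Y.~Okamoto, R.~Paturi, S.~Saurabh, and M.~Wahlstr\"om. On problems as hard as
CNF-SAT. \emph{ACM Trans. Algorithms} 12, 2016.

\bibitem{FMR} E.~Fischer, J.~A. Makowsky, and E.~V. Ravve. Counting truth
assignments of formulas of bounded tree-width or clique-width.
\emph{Discrete Appl. Math.} 156, 2008.

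\bibitem{GHO} R.~Ganian, P.~Hlin\v{e}n\'y, and J.~Obdr\v{z}\'alek. Better
algorithms for satisfiability problems for formulas of bounded rank-width. In
\emph{FSTTCS 2010}. arXiv:1006.5621.

\bibitem{GS} M.~Grohe and P.~Schweitzer. Computing with tangles.
\emph{SIAM J. Discrete Math.} 30, 2016.

\bibitem{HO} P.~Hlin\v{e}n\'y and S.~Oum. Finding branch-decompositions and
rank-decompositions. \emph{SIAM J. Comput.} 38, 2008.

\bibitem{Iwa} K.~Iwama. CNF satisfiability test by counting and polynomial
average time. \emph{SIAM J. Comput.} 18, 1989.

\bibitem{KO} T.~Korhonen and S.~Oum. Branch-width of connectivity functions is
fixed-parameter tractable. arXiv:2601.04756, 2026.

\bibitem{MIT} MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez,
M.~Hecher, J.~Li, and J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650,
2026.

\bibitem{OS06} S.~Oum and P.~Seymour. Approximating clique-width and
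branch-width. \emph{J. Combin. Theory Ser. B} 96, 2006.

\bibitem{OS07} S.~Oum and P.~Seymour. Testing branch-width.
\emph{J. Combin. Theory Ser. B} 97, 2007.

\bibitem{PW} S.~A. Perles and O.~Weinstein. A fast algorithm for subspace
convolution. arXiv:2611.13134, 2026.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors. X. Obstructions to
tree-decomposition. \emph{J. Combin. Theory Ser. B} 52, 1991.

\bibitem{STV} S.~H. S{\ae}ther, J.~A. Telle, and M.~Vatshelle. Solving \#SAT
and MaxSAT by dynamic programming. \emph{J. Artif. Intell. Res.} 54, 2015.

\bibitem{Sch} A.~Schrijver. A combinatorial algorithm minimizing submodular
functions in strongly polynomial time. \emph{J. Combin. Theory Ser. B} 80,
2000.

\end{thebibliography}
\end{document}
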